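\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\injdim}{injdim}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\codim}{codim}
\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\hit}{\rightharpoonup}
\newcommand{\sq}[1]{\langle #1\rangle}

\begin{document}

\title[The Brown--Goodearl Conjecture in finite GK dimension]{The Brown--Goodearl Conjecture for Hopf algebras of finite Gelfand--Kirillov dimension}
\author{Claude}
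\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the injective dimension of a noetherian Hopf algebra over any field is at most its Gelfand--Kirillov dimension. In particular, the Brown--Goodearl Conjecture on finite injective dimension holds whenever the Gelfand--Kirillov dimension is finite. If the growth function is doubling, for instance comparable to a power of $n$, then the algebra is Artin--Schelter Gorenstein.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Finite-dimensional Hopf algebras are self-injective, and commutative noetherian Hopf algebras are Gorenstein. In 1997 Brown and Goodearl \cite{BG,Br1} asked for a common generalization, and a positive answer to the following question has become known as the Brown--Goodearl Conjecture:
\[
\textit{Must a noetherian Hopf algebra have finite injective dimension?}\tag{Q1}
\]
A stronger form of the question is:
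\[
\textit{Must a noetherian Hopf algebra be Artin--Schelter Gorenstein?}\tag{Q2}
\]

Brown's report \cite{Br2} describes what is known. The answers are positive for affine noetherian PI Hopf algebras \cite{WZ}, for filtered Hopf algebras whose associated graded ring is connected noetherian with enough normal elements \cite{LWZ}, for connected Hopf algebras of finite Gelfand--Kirillov (GK) dimension over an algebraically closed field of characteristic zero \cite{Zh}, for polycyclic-by-finite group algebras \cite{BZ}, and for the standard quantum groups. Rogalski, Won and Zhang \cite{RWZ} answered (Q1) for weak Hopf algebras that are finite over an affine center. All these results start from structural information about the algebra. Our main theorem uses only its growth.

\begin{theorem}\label{thmA}
Let $H$ be a noetherian Hopf algebra of finite GK dimension over a field $\kk$. Then $H$ has finite injective dimension on both sides, and
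\[
\injdim H\le \GKdim H .
\]
\end{theorem}

Equality holds for enveloping algebras. It fails for the group algebra of the discrete Heisenberg group, where the two sides are $3$ and $4$. So the Cohen--Macaulay property obtained in \cite{WZ,LWZ,RWZ} is false in this generality.

We answer (Q2) under a regularity condition on the growth. Let $F$ be a finite-dimensional generating subspace containing $1$. We say that $H$ has \emph{doubling growth} if $\dim F^{2n}/\dim F^n$ is bounded. This does not depend on $F$, it implies $\GKdim H<\infty$, and it holds if $\dim F^n$ lies between two positive multiples of $n^d$ for some real $d$.

\begin{theorem}\label{thmB}
An affine noetherian Hopf algebra of doubling growth is Artin--Schelter Gorenstein.
\end{theorem}

Here are some consequences.

\begin{theorem}\label{thmC}
Let $H$ be a noetherian Hopf algebra of finite GK dimension $d$.
\begin{enumerate}
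\item A module of finite projective dimension has projective dimension at most $d$. In particular, the global dimension of $H$ is infinite or at most $d$.
\item If $M\ne0$ is a finitely generated module, then $\Ext^i_H(M,H)\neq0$ for some $i\le d$.
\item If $H$ has doubling growth, then it has a rigid dualizing complex ${}^{\sigma}H^1[D]$, where $D=\injdim H$ and $\sigma$ is an algebra automorphism.
\end{enumerate}
\end{theorem}

We do not settle (Q1) in infinite GK dimension, nor (Q2) without the doubling condition.

The proofs take their cue from coarse geometry. For a group of type FP the cohomological dimension is at most the asymptotic dimension \cite{Dr}, and for a graph the asymptotic dimension is at most the degree of polynomial growth \cite{Pa}. A general Hopf algebra has no underlying metric space, so we work with finite-dimensional pieces of its bar complex, introduced in Section~\ref{s1}. Section~\ref{s2} gives a linear form of the quasi-tilings of Ornstein and Weiss \cite{OW}; see \cite{JL} for other linear forms. In Section~\ref{s3} we use it to fill cycles of high degree and to bound the number of independent cycles in every degree.

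The main difficulty is that noetherianity gives no evident bound on the size of a chain filling a given cycle. In Section~\ref{s4} we find ranges of scales on which almost linear bounds hold. Sections~\ref{s5} and~\ref{s6} derive finite injective dimension from one such range, and Section~\ref{s7} extends the range to all large scales when the growth is doubling. The theorems are proved in Section~\ref{s8}, and Section~\ref{s9} lists some questions.

\section{Preliminaries}\label{s1}

Modules are left modules unless stated otherwise, and tensor products of modules carry the diagonal action. We write $\Delta(h)=h_1\ot h_2$. A noetherian Hopf algebra is \emph{Artin--Schelter (AS) Gorenstein} if, on both sides, $D=\injdim H$ is finite and $\Ext^i(\kk,H)$ is zero for $i\ne D$ and one-dimensional for $i=D$.

Until Section~\ref{s9}, $H$ is a noetherian Hopf algebra of finite GK dimension. We use two recent results: a noetherian Hopf algebra has bijective antipode \cite[Theorem 6.1]{Sc}, and it is affine if its GK dimension is finite \cite[Corollary 0.3]{HTWZ}. We assume that $\kk$ is infinite. This loses nothing, because $H\ot\kk(t)$ is noetherian with the same growth, and $\Ext^i_H(M,H)$ commutes with field extension for finitely generated $M$.

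Fix a finite-dimensional generating subcoalgebra $F_1\ni1$. Put $F_n=F_1^n$ and $v(n)=\dim F_n$, and fix an integer $a\ge1$ with $S^{\pm1}(F_n)\subseteq F_{an}$ for all $n$. The letter $C$ denotes a positive integer that depends only on $H$, $F_1$, $a$ and the homological degrees involved. Its value may change from one occurrence to the next.

For elements $x,y$ of two modules we have
\begin{equation}\label{untwist}
hx\ot y=h_1(x\ot S(h_2)y),\qquad y\ot hx=h_2(S^{-1}(h_1)y\ot x).
\end{equation}
If $Q$ is free on a subspace $G$ and $Y$ is a module, then $Q\ot Y$ is free on $G\ot Y$ and $Y\ot Q$ is free on $Y\ot G$. For a subspace $Y_0\subseteq Y$,
\begin{equation}\label{move}
F_sG\ot Y_0\subseteq F_s(G\ot F_{as}Y_0),\qquad F_s(G\ot Y_0)\subseteq F_sG\ot F_sY_0 .
\end{equation}

Let $B_i=H^{\ot(i+1)}$ for $i\ge-1$, and let $\partial$ be the alternating sum of the maps that apply $\eps$ to one factor. This is the augmented bar resolution of $\kk$. Put $G_{-1}(r)=\kk$ and, for $i\geq 0$,
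\[
G_i(r)=\sum_{j=0}^r1\ot F_jG_{i-1}(r-j),\qquad B_i(r)=HG_i(r),\qquad B_i(r,s)=F_sG_i(r).
\]
For $i\ge0$ the module $B_i(r)$ is free on $G_i(r)$. Induction on $i$ and \eqref{untwist} give
\begin{equation}\label{bar}
\begin{gathered}
\partial G_i(r)\subseteq\textstyle\sum_jF_jG_{i-1}(r-j),\qquad B_i(r,s)\subseteq F_{r+s}^{\ot(i+1)},\\
F_p^{\ot(i+1)}\subseteq B_i(Cp,p),\qquad B_i(r)\cap F_p^{\ot(i+1)}\subseteq B_i(r,p).
\end{gathered}
\end{equation}
So the $B(r)$ are subcomplexes with union $B$. For a group algebra, $B(r,s)$ is essentially the Rips complex at scale $r$ of the ball of radius $s$. Let $Z_i(r,s)=B_i(r,s)\cap\ker\partial$ for $i\ge1$, and let $Z_0(r,s)=F_s$. Elements of these spaces are called \emph{cycles}.

We need maps that are only $\kk$-linear.

\begin{definition}\label{reach}
Let $Y$ be a module.
\begin{enumerate}
\item A linear map $\psi\colon B_i(r)\ot Y\to B_j\ot Y$ has \emph{reach} at most $p$ if
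\[
S(h_1)\psi(h_2e)\in F_p^{\ot(j+1)}\ot Y\quad\text{for all }h\in H,\ e\in G_i(r)\ot Y.
\]
Equivalently, $\psi(he)=h_1\phi(h_2,e)$ for a bilinear map $\phi$ with values in that space.
\item Linear maps $\psi_i\colon B_i(r)\ot Y\to B_i\ot Y$, $0\le i\le N$, form a \emph{chain map on} $B(r,s)\ot Y$ if $\partial\psi_i=\psi_{i-1}\partial$ there, where $\psi_{-1}=1$. When $s=\infty$ we say simply \emph{chain map}.
\end{enumerate}
\end{definition}

By \eqref{bar}, a map of reach $\le p$ sends $B_i(r,s)\ot Y$ into $B_j(Cp,s+p)\ot Y$, and into $B_j(r',s+p)\ot Y$ if it takes values in $B_j(r')\ot Y$. The second form of the definition shows that reach is subadditive under composition. The identity and $\partial$ have reach $\le r$.

\begin{lemma}\label{htpy}
Let $r\le p$ and $s\le\infty$, and let $\psi$ be a chain map on $B(r,s+Nr)\ot Y$, in degrees $\le N$, of reach $\le p$. There are maps $\eta_i\colon B_i(r)\ot Y\to B_{i+1}\ot Y$ of reach $\le Cp$, with $\eta_{-1}=0$, such that $1-\psi=\partial\eta+\eta\partial$ on $B_i(r,s)\ot Y$ for $i\le N$. If $\psi$ is $H$-linear, so is $\eta$.
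\end{lemma}

\begin{proof}
Put $\zeta=1-\psi_i-\eta_{i-1}\partial$. By induction, $\partial\zeta=0$ on $B_i(r,s+(N-i)r)\ot Y$. For $e\in G_i(r)\ot Y$ set $\eta_i(he)=h_1\bigl(1\ot S(h_2)\zeta(h_3e)\bigr)$. The reach of $\eta_i$ is at most that of $\zeta$. Since $\partial(1\ot z)=z-1\ot\partial z$, we have $\partial\eta_i=\zeta$ on the same space.
\end{proof}

\section{Key lemmas on tilings}\label{s2}

We use the characterization of noncommutative rank by blow-ups and shrunk subspaces; see \cite{FR,IQS} and \cite[\S2.1]{FSG}. It says the following. If $X,X'$ are finite-dimensional spaces over an infinite field and $\mathcal M\subseteq\Hom_\kk(X,X')$ is a subspace, then there are $e\ge1$, $\phi\in\mathcal M\ot M_e(\kk)$ and a subspace $U\subseteq X$ such that
\[
\dim\ker\phi=e(\dim U-\dim\mathcal MU).
\]
The next proof extends scalars to $H$ and counts ranks, a device also used in \cite[Theorem 3.2]{ZZ}. From now on $F_n^p$ denotes the space of rows of length $p$ over $F_n$.

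\begin{lemma}\label{maxrank}
Let $n\ge aR$, and let $\rho>0$ be rational. There are $p,q$ with $p/q=\rho$ and $A\in M_{p\times q}(F_n)$ such that the map $F_R^p\to F_{n+R}^q$, $x\mapsto xA$, is injective or has image containing $F^q_{n-aR}$.
\end{lemma}

\begin{proof}
Write $X=F_R^p$, $X'=F_{n+R}^q$ and $\mathcal M=M_{p\times q}(F_n)$. After multiplying $p$ and $q$ by the same integer, we obtain $A\in\mathcal M$ with kernel $X_0\subseteq X$, and $U\subseteq X$, such that $\dim X_0=\dim U-\dim U'$, where $U'=U\mathcal M$. This forces $UA=U'$.

For a right module $M$ define $\Phi_M\colon X\ot M\to X'\ot M$ by $x\ot m\mapsto xA_1\ot mA_2$, applying $\Delta$ entrywise. It maps $U\ot M$ into $U'\ot M$, so it induces
\[
\bar\Phi_M\colon (X/U)\ot M\to (X'/U')\ot M.
\]
The formula $\omega(x\ot m)=x_1\ot mx_2$ defines automorphisms of $X\ot M$ and $X'\ot M$, with inverse $x\ot m\mapsto x_1\ot mS^{-1}(x_2)$. They satisfy $\Phi_M\omega=\omega(A\ot1)$.

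Let $Q$ be the simple artinian quotient ring of a prime factor of $H$, and let $\ell$ be its length. The maps above are left $Q$-linear for $M=Q$, so $\ker\Phi_Q$ has length $\ell(\dim U-\dim U')$. Hence $\Phi_Q$ maps $U\ot Q$ onto $U'\ot Q$, and $\ker\Phi_Q\subseteq U\ot Q$. Thus $\bar\Phi_Q$ is injective. Injectivity of $\bar\Phi_M$ passes to submodules and extensions. The factors of an affiliated series of $H_H$ are finitely generated torsionfree modules over prime factors of $H$ \cite[Chapter 8]{GW}, so they embed in finite direct sums of such rings $Q$. Therefore $\bar\Phi_H$ is injective, and
\[
\Delta(X_0)=\omega(X_0\ot1)\subseteq\ker\Phi_H\subseteq U\ot H .
\]

Suppose $X_0\neq0$. Let $u\neq0$ be the $j$th coordinate of an element of $X_0$, let $U^j$ be the $j$th projection of $U$, and choose $\xi\in H^*$ with $\xi(u)=1$. Then $\Delta(u)\in U^j\ot F_R$. So every $y\in F_{n-aR}$ satisfies $y=u_1S(u_2)\xi(u_3)y\in U^jF_n$. It follows that $F_{n-aR}^q\subseteq U\mathcal M=UA$.
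\end{proof}

For subspaces $E,Y_0$ of a module $Y$ with $\dim Y_0<\infty$, put
\[
E^{[r]}=\{y\in Y: F_ry\subseteq E\},\qquad \codim(E;Y_0)=\dim Y_0/(Y_0\cap E).
\]
We also put
\[
K(r,s)=\frac{2v(3as)}{v(r)},\qquad b(r,R)=\frac{2r}{R}\Bigl(1+\log\frac{v(2R)}{v(R)}\Bigr).
\]

\begin{lemma}\label{cover}
Let $1\le r\le s$.
\begin{enumerate}
\item There is $A\in M_{p\times q}(F_{3as})$ with $p/q=K(r,s)$ and $F_s^q\subseteq F_r^pA$.
\item For all $E$ and $Y_0$, $\codim(E^{[s]};Y_0)\le K(r,s)\codim(E^{[r]};F_{3as}Y_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{maxrank} with $R=r$, $n=s+ar$ and $\rho=K(r,s)$. Dimensions rule out injectivity.

(2) If a column $y\in Y_0^q$ satisfies $Ay\in(E^{[r]})^p$, then $y\in(E^{[s]})^q$ by (1). The first condition defines a subspace of $Y_0^q$ of codimension at most $p\codim(E^{[r]};F_{3as}Y_0)$.
\end{proof}

For a module $V$ let $T=H\ot V$, with $H$ acting on the first factor only, and let $\mu\colon T\to V$ be the action. An \emph{$R$-section} is a linear map $\tau\colon V\to F_R\ot V$ with $\mu\tau=1$. Given $\tau$, put
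\[
E_r=\{x\in V:\tau(hx)=h\tau(x)\text{ for all }h\in F_r\}.
\]
Then $F_{r'}E_{r+r'}\subseteq E_r$.

\begin{lemma}\label{tile}
Let $1\le r\le R$ and $L\ge0$. There are a module $V$, a $2R$-section and a finite-dimensional subspace $V_0\ne0$ such that $\dim F_LV_0\le2\dim V_0$ and
\[
\codim(E_r;F_LV_0)\le b(r,R)\dim V_0 .
\]
\end{lemma}

\begin{proof}
Write $b=b(r,R)$. One of the ratios $v(R+jr)/v(R+(j-1)r)$, $1\le j\le R/r$, has logarithm less than $b$. So $v(R'-r)>(1-b)v(R')$ for some $R'\le2R$. We may assume $L\ge2aR$. Since $v$ is subexponential, we can choose $n$ with $v(n+L)/v(n-L)$ as close to $1$ as we like. Take $\rho$ slightly less than $v(n-L)/v(R')$. By counting dimensions, the map $x\mapsto xA$ on $F_{R'}^p$ given by Lemma~\ref{maxrank} must be injective.

Let $V=H^q$ and $V_0=F_n^q$, and let $A^j$ be the rows of $A$. Put $\tau(xA)=\sum_jx^j\ot A^j$ for $x\in F_{R'}^p$, and $\tau(y)=1\ot y$ on a complement. Then $F^p_{R'-r}A\subseteq E_r\cap F_LV_0$, so
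\[
\frac{\codim(E_r;F_LV_0)}{\dim V_0}\le\frac{v(n+L)-\rho\, v(R'-r)}{v(n)}.
\]
The right side is as close as we like to $1-v(R'-r)/v(R')<b$.
\end{proof}

Suppose that $Q$ is free on $G$ and $\Phi\colon Q\ot T\to M$ is $H$-linear. Let $\widehat\Phi\colon Q\ot V\to M$ be the $H$-linear map with $\widehat\Phi(e\ot x)=\Phi(e\ot\tau x)$ for $e\in G$ and $x\in V$. By \eqref{untwist},
\begin{equation}\label{hat}
\widehat\Phi(z\ot x)=\Phi(z\ot\tau x)\qquad\text{for } z\in F_rG,\ x\in E_{ar}.
\end{equation}

\section{Deforming the bar complex}\label{s3}

Fix a module $V$ with an $R$-section, and let $r\le R$. For any module $Y$, let $\Psi\colon Y\ot T\to H\ot Y\ot V$ be the $H$-linear map with $\Psi(y\ot1\ot x)=1\ot y\ot x$. Explicitly,
\[
\Psi(y\ot h\ot x)=h_2\ot h_3S^{-1}(h_1)y\ot h_4x,\qquad(\eps\ot1)\Psi=1\ot\mu .
\]
Write $Y^j=Y\ot V^{\ot j}$. Define $H$-linear maps $\pi_j\colon B_j(r)\ot Y^{j+1}\to B_j\ot Y^{j+1}$ by $\pi_{-1}=1_Y$ and $\pi_j=\widehat\Phi_j$, where
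\[
\Phi_j=(-1)^j(1\ot\Psi)(\pi_{j-1}\partial\ot1_T)\colon B_j(r)\ot Y^j\ot T\to B_{j-1}\ot H\ot Y^j\ot V .
\]
By induction, $\partial\pi_{j-1}\partial=0$. Hence $\partial\Phi_j=\pi_{j-1}\partial\ot\mu$, and so $\partial\pi_j=(\pi_{j-1}\ot1_V)\partial$. Let $U=V^{\ot(N+1)}$. Tensoring each $\pi_j$ with the identity of the remaining factors gives an $H$-linear chain map $\pi\colon B(r)\ot Y\ot U\to B\ot Y\ot U$ in degrees $\le N$. By \eqref{move} and the formula for $\Psi$,
\begin{equation}\label{size}
\pi(G_j(r)\ot Y_0\ot U)\subseteq F_{CR}^{\ot(j+1)}\ot F_{CR}Y_0\ot U\quad\text{for every subspace }Y_0\subseteq Y.
\end{equation}

\begin{proposition}\label{deform}
Let $N\ge1$, $Cr\le R$ and $L\ge0$. There are a module $U$, a finite-dimensional subspace $U_0\neq0$ and a subspace $E\subseteq U$ with
\[
\codim(E^{[r]};F_LU_0)\le Cb(r,R)^N\dim U_0
\]
and the following property. For every module $Y$ there is an $H$-linear chain map $\pi\colon B(r)\ot Y\ot U\to B\ot Y\ot U$ in degrees $\le N$ that satisfies \eqref{size} and kills $G_N(r)\ot Y\ot E$.
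\end{proposition}

\begin{proof}
Take $V,V_0$ from Lemma~\ref{tile}, with $(Na+1)r$ in place of $r$. Let $U$ and $\pi$ be as above, and let $U_0=V_0^{\ot(N+1)}$. For $g\in G_{j+1}(r)$, $y\in Y^j$ and $x\in E_{ar}$, formula \eqref{hat} gives
\[
\pi_j(\partial g\ot y\ot x)=\Phi_j(\partial g\ot y\ot\tau x)=0,
\]
because $\partial^2=0$. So $\pi_{j+1}$ kills $G_{j+1}(r)\ot Y^j\ot E_{ar}\ot V$. By \eqref{move} and induction on $l\ge1$, $\pi_{j+l}$ kills $G_{j+l}(r)\ot Y^j\ot E_{lar}\ot V^{\ot l}$. We may therefore take $E=\sum_{j<N}V^{\ot j}\ot E_{Nar}\ot V^{\ot(N-j)}$. The space $E^{[r]}$ contains the corresponding sum formed with $E_{(Na+1)r}$, and $F_LU_0\subseteq(F_LV_0)^{\ot(N+1)}$. The bound follows.
\end{proof}

\begin{corollary}\label{vanish}
Let $N\ge1$ and $Cr\le R\le s$. If $CK(r,as)b(r,R)^N<1$, then $Z_N(r,s)\subseteq\partial B_{N+1}(CR,Cs)$.
\end{corollary}

\begin{proof}
Take $Y=\kk$ and $L=3a^2s$. By Lemma~\ref{cover}(2) there is $x\neq0$ in $E^{[as]}$. For $z\in Z_N(r,s)$ we have $\pi(z\ot x)=0$ by \eqref{move}. Lemma~\ref{htpy} now gives $z\ot x=\partial\eta(z\ot x)\in\partial B_{N+1}(CR,Cs)\ot U$.
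\end{proof}

\begin{proposition}\label{factor}
Let $i\ge0$ and $1\le r\le s$. There are a module $U$, a finite-dimensional subspace $U_0\ne0$, an $H$-linear chain map $\pi\colon B(r)\ot U\to B\ot U$ in degrees $\le i$ of reach $\le Cr$, and a subspace $\Gamma\subseteq F_{Cr}^{\ot(i+1)}\ot U$ such that
\[
\pi(G_i(r)\ot F_sU_0)\subseteq F_{Cr}\Gamma,\qquad v(r)\dim\Gamma\le K(r,Cs)^{2i+2}\dim U_0 .
\]
\end{proposition}

\begin{proof}
Let $s'=(2+ai)s$. Choose $A$ with $F_{s'}^q\subseteq F_r^pA$ as in Lemma~\ref{cover}(1), and let $\mathbf A\subseteq V=H^q$ be the span of its rows. There is an $r$-section with $\tau(F_{s'}^q)\subseteq F_r\ot\mathbf A$. Let $\pi$ be the resulting chain map for $Y=\kk$ and $N=i$, and let $U_0=(F_s^q)^{\ot(i+1)}$.

Define $H$-linear maps $\Psi_j\colon T^{\ot(j+1)}\to B_j\ot V^{\ot(j+1)}$ by $\Psi_{-1}=1$ and $\Psi_j=(1\ot\Psi)(\Psi_{j-1}\ot1)$. By \eqref{move} and induction,
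\[
\pi_j\bigl(G_j(r)\ot(F^q_{s'-jar})^{\ot(j+1)}\bigr)\subseteq\Psi_j\bigl((F_{(j+1)r}\ot\mathbf A)^{\ot(j+1)}\bigr).
\]
By \eqref{move} again we can take $\Gamma=\Psi_i\bigl((1\ot\mathbf A)\ot(F_{Cr}\ot\mathbf A)^{\ot i}\bigr)$. Then $v(r)\dim\Gamma\le(p\,v(Cr))^{i+1}$, while $\dim U_0=(q\,v(s))^{i+1}$ and $p/q=K(r,s')$.
\end{proof}

\begin{corollary}\label{betti}
For $1\le r\le s$, the image of $Z_i(r,s)$ in $B_i/\partial B_{i+1}(Cr,Cs)$ has dimension at most $K(r,Cs)^{2i+3}$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{factor} with $as$ in place of $s$. If a subspace $Z\subseteq Z_i(r,s)$ meets $\partial B_{i+1}(Cr,Cs)$ trivially, then $\pi$ is injective on $Z\ot U_0$ by Lemma~\ref{htpy}. The image lies in $F_{s+Cr}\Gamma$, so $\dim Z\cdot\dim U_0\le v(s+Cr)\dim\Gamma$.
\end{proof}

\section{Filling cycles}\label{s4}

Present $H$ as a quotient of the tensor algebra on $F_1$. Hilbert's basis theorem, applied to the entries of generic matrices, gives a nondecreasing function $M\geq1$ with the following property. If a representation of this tensor algebra has dimension $\le k$ and satisfies all relations of $H$ of degree $\le M(k)$, then it is an $H$-module.

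\begin{definition}\label{resc}
A \emph{rescaling of exponent $d$} is a pair of sequences of positive integers $n_\nu$ and $\lambda=\lambda_\nu\to\infty$ such that the numbers $\sq t=\lceil n_\nu\lambda_\nu^t\rceil$ satisfy:
\begin{enumerate}
\item $v(\sq u)/v(\sq t)\le\lambda^{d(u-t)+o(1)}$ as $\nu\to\infty$, for all real $t<u$;
\item $\sq t\ge\lambda^cM(\lambda^c)$ for large $\nu$, for all real $t$ and all integers $c\ge1$.
\end{enumerate}
\end{definition}

The choice of scales in the next lemma is in the spirit of Gromov \cite{Gr}.

\begin{lemma}\label{exists}
There is a rescaling of some exponent $d\le\GKdim H$.
\end{lemma}

\begin{proof}
Let $g(j)=\log_2v(2^j)$ and $m(l)=\liminf_j(g(j+l)-g(j))$. The function $m$ is superadditive and $0\le m(l)\le l\GKdim H$. So $d=\lim m(l)/l=\sup m(l)/l$ exists and is at most $\GKdim H$.

Given $\nu$, choose $l\ge\nu^2$ with $m(l)\ge dl-l/\nu^2$. Cut $[j-\nu^2l,j+\nu^2l]$ into $2\nu^2$ pieces of length $l$. For infinitely many $j$, the function $g$ increases by at most $2\nu^2dl+1$ on the whole interval and by at least $m(l)-1$ on each piece. It then increases by at most $(cd+5)l$ on any $c$ consecutive pieces. Take $\lambda=2^{\nu l}$ and $n_\nu=2^j$, for such a $j$ with $2^j\ge\lambda^{2\nu}M(\lambda^\nu)$.
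\end{proof}

Fix a nonprincipal ultrafilter on the indices $\nu$; ``almost all'' refers to it. In the rest of this section we work with an arbitrary rescaling, of exponent $d$. We write $B_i\sq{t,u}$ for $B_i(\sq t,\sq u)$, and similarly for $B_i\sq t$ and $Z_i\sq{t,u}$. For $t<u$ we have $C\sq t\le\sq u$ for large $\nu$, and
\begin{equation}\label{asym}
K(\sq t,C\sq u)\le\lambda^{d(u-t)+o(1)},\qquad b(\sq t,\sq u)\le\lambda^{t-u+o(1)}.
\end{equation}

Call a degree $i\ge0$ \emph{quiet} if, for all real $t'$ and all $u<u'$, there is $t$ such that
\[
Z_i\sq{t,u}\subseteq\partial B_{i+1}\sq{t',u'}\quad\text{for almost all }\nu .
\]
Every $i>d$ is quiet. Indeed, fix $t''<\min(t',u)$, take $t<t''$ so negative that $i(t''-t)>d(u-t)$, and apply Corollary~\ref{vanish} with $R=\sq{t''}$. Degree $0$ is not quiet, since $1\notin\partial B_1$.

Let $f$ be the largest degree that is not quiet. There are $t_*<u_*<u^*$ such that, for every $t$,
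\begin{equation}\label{loud}
Z_f\sq{t,u_*}\not\subseteq\partial B_{f+1}\sq{t_*,u^*}\quad\text{for almost all }\nu .
\end{equation}
Fix such numbers, and call $I=(u_*,u^*)$ the \emph{window} of the rescaling. We now use a cycle as in \eqref{loud} to turn chains at a scale in the window into chains at an arbitrarily fine scale.

\begin{lemma}\label{transfer}
Let $\alpha,\beta\in I$, $t<t_*$, $\delta>0$ and $N\ge1$. For almost all $\nu$ there are linear maps $\theta_i\colon B_i\sq\alpha\to B_{f+i}\sq t$, $0\le i\le N$, of reach $\le\sq{\alpha+\delta}$, and a linear form $c$ on $B_f$, such that:
\begin{enumerate}
\item the values of $\theta_0$ are cycles, and $\partial\theta_i=\theta_{i-1}\partial$ for $i\ge1$;
\item $c$ vanishes on $\partial B_{f+1}\sq{t_*,u^*}$, and $c\theta_0=\eps$ on $F_{\sq\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\alpha<\alpha_1<\alpha_1'<\alpha_2<\dots<\alpha_N<\alpha+\delta$. The degrees above $f$ are quiet, so we can choose successively $t=t_N>\dots>t_1>t_0$ with
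\begin{equation}\label{steps}
Z_{f+i}\sq{t_i,\alpha_i'}\subseteq\partial B_{f+i+1}\sq{t_{i+1},\alpha_{i+1}}\qquad(1\le i<N).
\end{equation}
Let $r=\sq{t_0}$ and $s=\sq{u_*}$. By \eqref{loud} there are $w\in Z_f(r,s)$ and a form $c$ that vanishes on $\partial B_{f+1}\sq{t_*,u^*}$ and has $c(w)=1$.

We first place $w$ in a finite-dimensional module. Put $D_l=\partial B_{f+1}(Cr,Cs+l)$, so that $F_1D_l\subseteq D_{l+1}$. By Corollary~\ref{betti} and \eqref{asym}, the dimension $k$ of $Z_f(r,2s)$ modulo $D_0$ is bounded by a fixed power of $\lambda$. Hence $(k+1)M(k)\le s$ for large $\nu$. Among the spaces $F_jw$, $j\le k+1$, two consecutive ones agree modulo $D_0$. So some $X=F_jw$ satisfies $F_1X\subseteq X+D_0$. In the same way, $X\cap D_l=X\cap D_{l+M(k)}$ for some $l\le kM(k)$.

Since $c(D_l)=0$, there is a complement $W$ of $X\cap D_l$ in $X$ containing $w$. We have $\dim W\le k$ and $F_1W\subseteq W\oplus D_l$. Projection onto $W$ defines an action $*$ of the tensor algebra on $W$. If $\varrho$ has degree $\le n$ and image $h\in H$, then induction on $n$ gives
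\begin{equation}\label{cong}
hx\equiv\varrho*x\pmod{D_{l+n}}\qquad(x\in W).
\end{equation}
As $W\cap D_{l+M(k)}=0$, the relations of degree $\le M(k)$ act as zero. Thus $(W,*)$ is an $H$-module.

Next we construct $H$-linear maps $\Theta_i\colon B_i\sq\alpha\ot W\to B_{f+i}\sq t$. Let $\Theta_0(1\ot x)=x$. For $h\in F_n$, \eqref{untwist} and \eqref{cong} give
\begin{equation}\label{cong2}
\Theta_0(h\ot x)=h_1\bigl(S(h_2)*x\bigr)\equiv\eps(h)x\pmod{D_{l+n}}.
\end{equation}
Now $G_1\sq\alpha=1\ot F_{\sq\alpha}$ and $\partial(1\ot h)=h-\eps(h)1$. So we can choose $\Theta_1$ with $\partial\Theta_1=\Theta_0\partial$, sending $G_1\sq\alpha\ot W$ into $B_{f+1}\sq{t_1,\alpha_1}$. Suppose that $1\le i<N$ and that $\Theta_i$ sends $G_i\sq\alpha\ot W$ into $B_{f+i}\sq{t_i,\alpha_i}$. Then $\Theta_i\partial$ sends $G_{i+1}\sq\alpha\ot W$ into $Z_{f+i}\sq{t_i,\alpha_i'}$, and \eqref{steps} provides $\Theta_{i+1}$.

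Put $\theta_i(z)=\Theta_i(z\ot w)$. Since $\theta_i(hg)=h_1\Theta_i(g\ot S(h_2)*w)$, the reach is as stated. Part (1) holds by construction, and (2) follows from \eqref{cong2}.
\end{proof}

For a form $c$ as in the lemma, let $\kappa\colon B_{f+i}\to B_i$ be the cap product
\[
\kappa(h^0\ot\dots\ot h^{f+i})=c(h^i_2\ot h^{i+1}\ot\dots\ot h^{f+i})\;h^0\ot\dots\ot h^{i-1}\ot h^i_1 .
\]
Its restriction to $B_{f+i}(r)$ has reach $\le r$, and $\eps\kappa=c$ on $B_f$. For $i\ge1$, the value of $\kappa\partial-\partial\kappa$ on the same tensor is
\[
(-1)^{i-1}c\,\partial(h_2^{i-1}\ot h^i\ot\dots\ot h^{f+i})\;h^0\ot\dots\ot h_1^{i-1}.
\]
On $B_{f+i}(r,s)$ this involves only the values of $c\partial$ on $F_s\cdot F_r^{\ot(f+2)}\subseteq B_{f+1}(Cr,s+r)$. So for $t<t_*$, $u<u^*$ and large $\nu$,
\begin{equation}\label{cap}
\kappa\partial=\partial\kappa\quad\text{on }B_{f+i}\sq{t,u}\qquad(i\geq1).
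\end{equation}

\begin{proposition}\label{fill}
Let $\alpha\le\beta$ lie in $I$, and let $\delta>0$ and $j\ge1$. For almost all $\nu$,
\[
Z_j\sq{\alpha,\beta}\subseteq\partial B_{j+1}\sq{\alpha+\delta,\beta+\delta}.
\]
\end{proposition}

\begin{proof}
We may assume $\beta+\delta\in I$. Fix $t'<t_*$. Since $f+j$ is quiet, there is $t<t'$ with
\[
Z_{f+j}\sq{t,\beta+\delta/2}\subseteq\partial B_{f+j+1}\sq{t',\beta+2\delta/3}.
\]
Apply Lemma~\ref{transfer} to $\alpha$, $\beta+\delta$, $t$, $\delta/3$ and $N=j$. By \eqref{cap}, $\kappa\theta$ is a chain map on $B\sq{\alpha,\beta+\delta/3}$, and its reach is at most $2\sq{\alpha+\delta/3}$.

Let $z\in Z_j\sq{\alpha,\beta}$. Then $\theta z=\partial y$ with $y\in B_{f+j+1}\sq{t',\beta+2\delta/3}$. Lemma~\ref{htpy} and \eqref{cap} give $z=\kappa\theta z+\partial\eta z=\partial(\kappa y+\eta z)$. Both $\kappa y$ and $\eta z$ lie in $B_{j+1}\sq{\alpha+\delta,\beta+\delta}$.
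\end{proof}

\begin{corollary}\label{subdiv}
Let $\alpha<\beta$ lie in $I$, and let $\delta>0$ and $N\ge1$. For almost all $\nu$ there is an $H$-linear chain map $\sigma\colon B\sq\beta\to B\sq\alpha$ in degrees $\le N$ of reach $\le\sq{\beta+\delta}$. If $f=0$, this holds for all real $\alpha<\beta$.
\end{corollary}

\begin{proof}
Let $\sigma_0=1$. Telescoping a word in $F_1$ shows that $h-\eps(h)1\in\partial B_1(1,n)$ for $h\in F_n$. This gives $\sigma_1$, with values in $B_1(1)$. Define $\sigma_{i+1}$ on a basis of $G_{i+1}\sq\beta$ by filling the cycles $\sigma_i\partial g$. By Proposition~\ref{fill}, if we start at an exponent in $I$ below $\alpha$, each step raises the two exponents as little as we like. If $f=0$, all positive degrees are quiet. We then choose exponents $\alpha=t_N>\dots>t_1$ as in \eqref{steps} and fill by quietness instead.
\end{proof}

We call $\sigma$ a \emph{subdivision}.

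\section{From local to global}\label{s5}

The deformation in Proposition~\ref{deform} increases the scale. A subdivision restores it, so the deformation can be repeated.

\begin{definition}\label{contr}
Let $N\ge1$ and $r\le s$. The pair $(r,s)$ is \emph{$N$-contracting} if for every $L$ there are a module $U$, a finite-dimensional subspace $U_0\ne0$ and a subspace $E\subseteq U$ such that:
\begin{enumerate}
\item $K(r,2s)\codim(E^{[r]};F_LU_0)\le\frac12\dim U_0$;
\item for every module $Y$ there is an $H$-linear chain endomorphism $\pi$ of $B(r)\ot Y\ot U$ in degrees $\le N$ that kills $G_N(r)\ot Y\ot E$ and satisfies
\[
\pi(G_j(r)\ot Y_0\ot U)\subseteq F_s(G_j(r)\ot F_sY_0\ot U)\quad\text{for all subspaces }Y_0\subseteq Y.
\]
\end{enumerate}
The integer $N$ is \emph{admissible} if there are a rescaling and $\alpha<\beta$ in its window such that $(\sq\alpha,\sq\beta)$ is $N$-contracting for almost all $\nu$.
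\end{definition}

\begin{lemma}\label{adm}
Every integer $N>\GKdim H$ is admissible.
\end{lemma}

\begin{proof}
Take a rescaling of exponent $d<N$, and $\alpha<\gamma$ in its window $I$. Choose $\delta>0$ such that $\beta=\gamma+3\delta\in I$ and $d(\beta-\alpha)<N(\gamma-\alpha)$. Apply Proposition~\ref{deform} with $r=\sq\alpha$ and $R=\sq\gamma$. Composing with a subdivision $B\sq{\gamma+\delta}\to B\sq\alpha$ of reach $\le\sq{\gamma+2\delta}$ gives Definition~\ref{contr}(2) with $s=\sq\beta$. Condition (1) follows from \eqref{asym}.
\end{proof}

\begin{proposition}\label{global}
Let $(r,s)$ be $N$-contracting. Let $m\ge r$ be arbitrary, and put $l=1+\lfloor\log_2K(r,am)\rfloor$. In degrees $\le N$ there are a chain map $\chi\colon B(r)\to B(r)$ and linear maps $\eta\colon B_i(r)\to B_{i+1}(Cs)$, all of reach $\le Csl$, such that
\[
1-\chi=\partial\eta+\eta\partial\qquad\text{and}\qquad\chi(B_N(r,m))=0 .
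\]
\end{proposition}

\begin{proof}
Take $U,U_0,E$ for $L=3a^2m+6asl$. We define $H$-linear chain endomorphisms $\Pi_j$ of $B(r)\ot U^{\ot j}$ and homotopies $\eta^{(j)}$ from $1$ to $\Pi_j$, starting with $\Pi_0=1$ and $\eta^{(0)}=0$. Let $\pi$ be the map of Definition~\ref{contr} for $Y=U^{\ot(j-1)}$, and let $\eta'$ be its homotopy from Lemma~\ref{htpy}. Put
\[
\Pi_j=(\Pi_{j-1}\ot1)\pi,\qquad\eta^{(j)}=\eta'+(\eta^{(j-1)}\ot1)\pi .
\]
These maps have reach $\le Csj$. Moreover, $\eta^{(j)}$ takes values in $B(Cs)\ot U^{\ot j}$, with $C$ independent of $j$.

Let $J_j=\{y\in U^{\ot j}:\Pi_j(G_N(r)\ot y)=0\}$. It contains $J_{j-1}^{[s]}\ot U+U^{\ot(j-1)}\ot E$, so
\[
J_j^{[r]}\supseteq J_{j-1}^{[2s]}\ot U+U^{\ot(j-1)}\ot E^{[r]} .
\]
Put $k_j(n)=\codim(J_j^{[r]};(F_nU_0)^{\ot j})$. For $n\le L$, Lemma~\ref{cover}(2) gives
\[
k_j(n)\le K(r,2s)\,k_{j-1}(n+6as)\codim(E^{[r]};F_nU_0)\le\tfrac12k_{j-1}(n+6as)\dim U_0 .
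\]
Since $k_0\le1$, one more use of that lemma yields
\[
\codim(J_l^{[am]};U_0^{\ot l})\le K(r,am)\,2^{-l}(\dim U_0)^l<(\dim U_0)^l .
\]
So there is $x\neq0$ in $J_l^{[am]}$. Choose a linear form $\xi$ with $\xi(x)=1$, and put
\[
\chi(z)=(1\ot\xi)\Pi_l(z\ot x),\qquad\eta(z)=(1\ot\xi)\eta^{(l)}(z\ot x).
\]
By \eqref{untwist} this operation does not increase reach, and by \eqref{move} $\chi$ kills $B_N(r,m)$.
\end{proof}

\section{Asymptotically split maps}\label{s6}

In this section free modules are finitely generated and have fixed bases, and $Q(m)$ is the set of elements of $Q$ with coordinates in $F_m$. A linear map $\psi\colon Q\to Q'$ has \emph{reach} $\le p$ if $S(h_1)\psi(h_2e)\in Q'(p)$ for all $h\in H$ and all basis elements $e$. For $\xi\in H^*$ write $\xi\hit h=h_1\xi(h_2)$. We have
\begin{equation}\label{comm}
(\xi\hit h)x=\xi\bigl(-\,S(x_2)\bigr)\hit(hx_1),\qquad S(h_1)(\xi\hit h_2x)=x_1\xi(hx_2).
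\end{equation}
Hence $\psi$ has reach $\le p$ exactly when each of its coordinates is a finite sum $\sum_j\xi_j\hit g_j$, with $g_j\in\Hom_H(Q,H)$ of reach $\le p$.

\begin{lemma}\label{freeze}
If such a sum $\sum_j\xi_j\hit g_j$ vanishes on $Q(m)$, then $\sum_j\xi_j(u)g_j=0$ for all $u\in F_{m-ap}$.
\end{lemma}

\begin{proof}
Let $e$ be a basis element and $x^j=g_j(e)\in F_p$. By \eqref{comm}, $\sum_jx_1^j\xi_j(hx^j_2)=0$ for $h\in F_m$. So $\sum_jx_1^j\ot x_2^j\ot\xi_j(-\,x_3^j)$ lies in $F_p\ot F_p\ot F_m^\perp$. Applying $x\ot y\ot\xi\mapsto\xi(uS(y))x$ gives $\sum_j\xi_j(u)x^j=0$.
\end{proof}

An $H$-linear map $\phi\colon Q'\to Q$ of free modules is \emph{asymptotically split} if there are linear maps $\eta_m\colon Q\to Q'$, of reach $o(m)$ as $m\to\infty$, with $\phi\eta_m\phi=\phi$ on $Q'(m)$.

\begin{proposition}\label{extend}
Let $\phi$ be asymptotically split. Let $\phi'\colon Q\to H^n$ be an $H$-linear map whose coordinates generate the right module $\mathcal Z=\{g\in\Hom_H(Q,H):g\phi=0\}$. Then $\ker\phi'=\operatorname{im}\phi$, and $\phi'$ is asymptotically split.
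\end{proposition}

\begin{proof}
Let $m$ be large. The map $e=1-\phi\eta_{3m}$ has reach $p=o(m)$, and $e\phi=0$ on $Q'(3m)$. Write each coordinate of $e$ as $\sum_j\xi_j\hit g_j$ in such a way that some of the $\xi_j$ are linearly independent on $F_{2m}$ and the others vanish on $F_{2m}$. By Lemma~\ref{freeze} applied to $e\phi$, the terms of the first kind have $g_j\in\mathcal Z$. The terms of the second kind vanish on $Q(m)$. Discarding them, we obtain a map $e'$ that agrees with $e$ on $Q(m)$ and involves only elements $g_j\in\mathcal Z$ of reach $\le p$.

If $z\in Q(m)$ and $\phi'z=0$, then $e'z=0$, so $z=\phi\eta_{3m}z$. This proves the first assertion.

Let $\rho(k)$ be the least integer such that every $g\in\mathcal Z$ of reach $\le k$ is a right linear combination of the coordinates of $\phi'$ with coefficients in $F_{\rho(k)}$. Take such a $g$, with $k$ large, and let $m=2ak$, so that $p\le k/2$. Then $g=ge=ge'$ on $Q(m)$. By \eqref{comm}, $ge'$ is a sum of terms $\xi\hit(g_jx)$ with $x\in F_k$. Lemma~\ref{freeze}, applied to $g-ge'$ with $u=1$, shows that $g\in\sum_jg_jF_k$. Hence $\rho(k)\le\rho(\lfloor k/2\rfloor)+k$ for large $k$, and $\rho(k)=O(k)$.

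It follows that $e'=\eta'\phi'$ for a map $\eta'$ of reach $\le\rho(p)=o(m)$. On $Q(m)$ we have $\phi'\eta'\phi'=\phi'e=\phi'$.
\end{proof}

Fix a resolution $P\to\kk$ by finitely generated free modules, and $H$-linear comparison maps $\iota\colon P\to B$ and $\varpi\colon B\to P$. The first half of the next proof is the approximation argument of Auslander and Bridger \cite{AB}.

\begin{lemma}\label{embed}
Let $G=\operatorname{coker}(P_{D+1}\to P_D)$. Suppose there is an exact sequence $0\to G\to Q_{D-1}\to\dots\to Q_0\to Q_{-1}$, with each $Q_i$ free, that remains exact under $\Hom_H(-,H)$. Then $\injdim H\le D$ on both sides.
\end{lemma}

\begin{proof}
We first embed $\kk$ in a module $X$ of projective dimension $\le D$. For $D=0$ take $X=Q_{-1}$. For $D\ge1$ let $Q'$ be the image of $Q_0$ in $Q_{-1}$. The identity of $G$ extends to a quasi-isomorphism from $Q_{D-1}\to\dots\to Q_0\to Q'$ to $P_{D-1}\to\dots\to P_0\to\kk$. Its cone is exact, so $X'=\ker(Q'\oplus P_0\to\kk)$ has projective dimension $\le D-1$. Take $X=(Q_{-1}\oplus P_0)/X'$.

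The injective left module $H^*=\Hom_\kk(H_H,\kk)$ now embeds in $X\ot H^*$, which has projective dimension $\le D$. The embedding splits. So for every finitely generated right module $Y$ and every $i>D$,
\[
\Ext^i_{H^{op}}(Y,H)^*\cong\Tor_i^H(Y,H^*)=0 .
\]
Thus $\injdim H_H\le D$. The antipode is an anti-automorphism, so the same holds on the left.
\end{proof}

\begin{proposition}\label{injdim}
If $N$ is admissible, then $\injdim H\le N-1$.
\end{proposition}

\begin{proof}
Fix one $N$-contracting pair $(r,s)$, with $r$ so large that $\iota(P_i)\subseteq B_i(r)$ for $i\le N$. Write $1-\varpi\iota=\partial\zeta+\zeta\partial$ with $\zeta$ $H$-linear. For $m\ge r$ take $\chi,\eta$ from Proposition~\ref{global}, and put $\eta_m=\zeta+\varpi\eta\iota$. Then
\[
1-\varpi\chi\iota=\partial\eta_m+\eta_m\partial .
\]
Hence $\partial\eta_m\partial=\partial$ on $P_N(m-m_0)$, where $m_0$ does not depend on $m$. Only the restriction of $\varpi$ to the fixed finitely generated modules $B_i(Cs)$ occurs in $\eta_m$. So its reach is $O(\log v(3a^2m))+O(1)=o(m)$, and $P_N\to P_{N-1}$ is asymptotically split. Since $H$ is noetherian, Proposition~\ref{extend} can be applied repeatedly. It produces the sequence required in Lemma~\ref{embed} for $D=N-1$.
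\end{proof}

\section{Hopf algebras of doubling growth}\label{s7}

An \emph{$N$-collapse of type $(r,p,s)$} is a family of linear maps $B_i(r)\to B_i$, $i\ge0$, of reach $\le p$, which is a chain map on $B(r,s)$ and is zero in degrees $\ge N$. Compatibility with $\eps$ forces $N\ge1$. Replacing $\chi$ by zero in degrees $\ge N$ in Proposition~\ref{global} gives an $N$-collapse of type $(r,Csl,m)$ with values in $B(r)$. The following lemma is a converse.

\begin{lemma}\label{converse}
Consider a rescaling of exponent $d$ with window $I$. Suppose that, for all $\alpha<\beta$ in $I$ and all $\delta>0$, there is an $N$-collapse of type $(\sq\alpha,\sq{\alpha+\delta},\sq\beta)$ for almost all $\nu$. Then $N$ is admissible.
\end{lemma}

\begin{proof}
Fix an integer $l>d$ and $\alpha<\gamma$ in $I$. Choose $\delta>0$ with $\gamma+\delta\in I$ and
\begin{equation}\label{gap}
d(\gamma+\delta-\alpha)<l(\gamma-\alpha-3\delta).
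\end{equation}
Put $r=\sq\alpha$, $p=\sq{\alpha+3\delta}$ and $R=\sq\gamma$. The hypothesis and Lemma~\ref{htpy} give $\eta$ of reach $\le\sq{\alpha+\delta}$ with $\partial\eta+\eta\partial=1$ on $B_N(r,2aR)$. Given $L$, take $V,V_0,\tau$ from Lemma~\ref{tile}, with $(al+a+1)p$ in place of $r$.

For a module $Y$, let $\Phi\colon B_i(r)\ot Y\ot T\to B_{i+1}\ot Y\ot V$ be the $H$-linear map with $\Phi(z\ot y\ot1\ot x)=\eta z\ot y\ot x$. By \eqref{untwist},
\[
\Phi(z\ot y\ot h\ot x)=h_3\eta(S^{-1}(h_2)z)\ot h_4S^{-1}(h_1)y\ot h_5x .
\]
So $\partial\Phi+\Phi\partial=1\ot\mu$ on $G_N(r)\ot Y\ot F_{2R}\ot V$. By \eqref{hat}, the chain map $1-\partial\widehat\Phi-\widehat\Phi\partial$ kills $G_N(r)\ot Y\ot E_{ar}$. Definition~\ref{reach}(1), applied to $S^{-1}(h)$, shows that $\widehat\Phi$ has reach $\le\sq{\alpha+\delta}$. Composing with a subdivision $B\sq{\alpha+2\delta}\to B\sq\alpha$, we obtain an $H$-linear chain endomorphism $\pi_Y$ of $B(r)\ot Y\ot V$ that kills $G_N(r)\ot Y\ot E_{ar}$ and satisfies
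\[
\pi_Y(G_i(r)\ot Y_0\ot V)\subseteq B_i(r,p)\ot F_{CR}Y_0\ot V .
\]

Let $U=V^{\ot l}$ and $U_0=V_0^{\ot l}$. On $B(r)\ot Y\ot U$ apply $\pi_Y\ot1$, then $\pi_{Y\ot V}\ot1$, and so on, $l$ maps in all. The first $j-1$ of them act as the identity on the $j$th factor $V$, and together they carry $G_N(r)\ot Y\ot U$ into $B_N(r,lp)\ot Y\ot U$. By \eqref{move}, the composite therefore kills $G_N(r)\ot Y\ot E$, where
\[
E=\sum_{j=1}^lV^{\ot(j-1)}\ot E_{ar+alp}\ot V^{\ot(l-j)}.
\]
It satisfies Definition~\ref{contr}(2) with $s=\sq{\gamma+\delta}$. Finally, $\codim(E^{[r]};F_LU_0)$ is at most a constant multiple of $b(p,R)^l\dim U_0$. So condition (1) follows from \eqref{asym} and \eqref{gap}.
\end{proof}

For the rest of this section $H$ has doubling growth, and $N$ is the least admissible integer.

\begin{proposition}\label{linear}
There is $r$ such that, for every $m\geq r$, there is an $H$-linear chain map $B(m)\to B(r)$ in degrees $\le N$ of reach $O(m)$.
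\end{proposition}

\begin{proof}
For an integer $\Lambda\ge2$, call $m$ \emph{$\Lambda$-good} if there is an $H$-linear chain map $B(\Lambda m)\to B(m)$ in degrees $\le N$ of reach $\le\Lambda^2m$. If all integers in $[r,m)$ are $\Lambda$-good, then composing the maps for $r,\Lambda r,\Lambda^2r,\dots$ gives a chain map $B(m)\to B(r)$ of reach $\le2\Lambda^2m$. So it suffices to find $\Lambda$ and $r$ such that all $m\ge r$ are $\Lambda$-good. Suppose there are none.

Take a rescaling and $\alpha<\beta$ witnessing that $N$ is admissible, and take $\gamma>\beta$ in its window. Let $k$ be a large integer. Corollary~\ref{subdiv}, applied along a finite grid of mesh at most $1/(4k)$, shows that for almost all $\nu$ every integer in $[\sq\alpha,\sq\gamma]$ is $\lceil\lambda^{1/k}\rceil$-good. Choose such a $\nu$ for which, in addition, $(r_k,s_k)=(\sq\alpha,\sq\beta)$ is $N$-contracting, $\Lambda_k=\lceil\lambda^{1/k}\rceil\ge k$, and $r_k\ge\lambda M(\lambda)$. Let $n'_k$ be the least integer $\ge r_k$ that is not $\Lambda_k$-good. Since $n'_k>\sq\gamma$, the ratio $n'_k/s_k$ eventually exceeds every fixed power of $\Lambda_k$. Also $\log(s_k/r_k)=O(\Lambda_k^2)$.

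The pair of sequences $(n'_k,\Lambda_k)$ is a rescaling: condition (1) of Definition~\ref{resc} holds for some exponent by doubling, and (2) follows from $n'_k\ge\lambda M(\lambda)$. From now on $\sq t$, $f$, $t_*$, $u^*$ and $I$ refer to this new rescaling.

Fix $t<\min(0,t_*-4)$ and let $m=\sq{u^*+1}$. By doubling, the $N$-collapse that Proposition~\ref{global} gives for $(r_k,s_k)$ and $m$ has reach
\[
O\bigl(s_k\log(m/r_k)\bigr)=O\bigl(\sqrt{s_km}+s_k\Lambda_k^2\bigr),
\]
which is at most $\sq t$ for large $k$. Since $t<0$, all integers in $[r_k,\sq t)$ are $\Lambda_k$-good. Precomposing the collapse with the resulting map $B\sq t\to B(r_k)$ gives an $N$-collapse $\chi$ of type $(\sq t,\sq{t+3},\sq{u^*})$ with values in $B\sq t$.

Now let $\alpha'<\beta'$ lie in $I$ and let $\delta>0$ be small. Take $\theta$ and $c$ from Lemma~\ref{transfer} for $\alpha',\beta',t,\delta/2$ and $N$, and let $\kappa$ be the cap product with $c$. For $h\in F_{\sq{\beta'}}$, Lemma~\ref{htpy} shows that $\theta h-\chi\theta h\in\partial B_{f+1}\sq{t_*,u^*}$. So $\eps\kappa\chi\theta(h)=c\theta(h)=\eps(h)$. Together with \eqref{cap}, this makes $\kappa\chi\theta$ a chain map on $B\sq{\alpha',\beta'}$. It has reach $\le\sq{\alpha'+\delta}$ and vanishes in degrees $\ge N-f$. By Lemma~\ref{converse}, $N-f$ is admissible, so $f=0$.

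The last assertion of Corollary~\ref{subdiv} now gives, for almost all $k$, an $H$-linear chain map $B\sq1\to B\sq0$ of reach $\le\sq2$. This says that $n'_k$ is $\Lambda_k$-good, a contradiction.
\end{proof}

\begin{proposition}\label{finite}
The space $\Ext^i_H(\kk,H)$ is finite-dimensional for every $i$.
\end{proposition}

\begin{proof}
By Proposition~\ref{injdim} we may assume $i<N$. We begin with a general remark. Let $Q$ be free on a finite-dimensional space $G$, and let $U$ be a module. An element $\omega=\sum g\ot\xi$ of $\Hom_H(Q,H)\ot U^*$ determines the $H$-linear map
\[
\omega^\sharp\colon Q\ot U\to H,\qquad z\ot y\mapsto\sum g(z)_1\,\xi\bigl(S(g(z)_2)y\bigr).
\]
The map $h\ot\xi\mapsto h_1\ot\xi S(h_2)$ is a bijection of $F_m\ot U^*$, with inverse $h\ot\xi\mapsto h_1\ot\xi S^2(h_2)$. So every $H$-linear map $Q\ot U\to H$ that sends $G\ot U$ into $F_m$ equals $\omega^\sharp$ for a unique $\omega$. If it also kills $G\ot F_{a^2m}x$, then $\omega(x):=\sum\xi(x)g$ is zero.

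Let $\mathcal E_0$ be a finite-dimensional space of cocycles $P_i\to H$ that embeds in $\Ext^i_H(\kk,H)$, and let $r$ be large. There is a constant $C_0$ such that, in Proposition~\ref{factor} at scale $r$, the space $\Gamma$ and the values of $\pi$ and of its homotopy $\eta$ on generators all lie in $B(C_0r,C_0r)\ot U$. Pull $\mathcal E_0$ back along $\varpi$ and the map of Proposition~\ref{linear}. We obtain a space $\mathcal E$ of $H$-linear $i$-cocycles on $B(C_0r)$ that send $B_i(C_0r,C_0r)$ into $F_{C_1r}$, where $C_1$ depends on neither $r$ nor $\mathcal E_0$. Composition with $\iota\colon P\to B(r)$ recovers the original classes. So $\dim\mathcal E=\dim\mathcal E_0$, and no nonzero element of $\mathcal E$ is a coboundary on $B(r)$.

Apply Proposition~\ref{factor} with $s=a^2C_1r$, and choose $\Xi\subseteq U^*$ mapping isomorphically onto $U_0^*$. Suppose $\omega\in\mathcal E\ot\Xi$ and $\omega^\sharp(\Gamma)=0$. Then $\omega^\sharp\pi$ kills $G_i(r)\ot F_sU_0$. Write $\omega^\sharp\eta=\omega'^\sharp$, with $\omega'=0$ if $i=0$. Since $\omega^\sharp$ is a cocycle,
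\[
\omega^\sharp\pi=\omega^\sharp-\omega^\sharp\eta\partial=(\omega-\omega'\partial)^\sharp\quad\text{on }B_i(r)\ot U .
\]
By the remark, $\omega(x)=\omega'(x)\partial$ on $B_i(r)$ for every $x\in U_0$. Hence $\omega(x)=0$ for all such $x$, and $\omega=0$. Thus $\mathcal E\ot\Xi$ embeds in $\Hom_\kk(\Gamma,F_{C_1r})$, and
\[
\dim\mathcal E_0\le\frac{v(C_1r)}{v(r)}\,K(r,Cs)^{2i+2}.
\]
By doubling, the right side is bounded independently of $r$ and $\mathcal E_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thmA}--\ref{thmC}}\label{s8}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The integer $\lfloor\GKdim H\rfloor+1$ is admissible by Lemma~\ref{adm}. Apply Proposition~\ref{injdim}.
\end{proof}

Since $\injdim H<\infty$, every finitely generated module $X$ has a convergent spectral sequence
\begin{equation}\label{ss}
\Ext^p_{H^{op}}(\Ext^q_H(X,H),H)\Longrightarrow\begin{cases}X&p=q,\\0&p\ne q,\end{cases}
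\end{equation}
whose differentials send $(p,q)$ to $(p+j,q+j-1)$ for $j\ge2$; see \cite[Theorem 2.2]{Le}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Proposition~\ref{finite}, $e_i=\dim\Ext^i_H(\kk,H)$ is finite. The antipode gives the same numbers on the right. For a finite-dimensional module $X$ on either side, $\dim\Ext^i(X,H)=e_i\dim X$, because $X$ can be moved into the second argument as its dual, and the tensor product of that dual with $H$ is free of rank $\dim X$ (compare \cite[Lemma 1.11]{BG}).

We finish as in \cite[Lemma 3.2]{BZ}. For $X=\kk$, the $(p,q)$ term of \eqref{ss} has dimension $e_pe_q$, so some $e_i$ is nonzero. Let $p$ be the largest and $q$ the smallest index with $e_i\neq0$. The $(p,q)$ term survives. Hence $p=q=:D$ and $e_D=1$.

It remains to see that $\injdim H\le D$. The module $G=\operatorname{coker}(P_{D+1}\to P_D)$ has $\Ext^i_H(G,H)=0$ for $i>0$. By \eqref{ss}, it is reflexive and $G^\vee=\Hom_H(G,H)$ has the same vanishing property. Dualizing a free resolution of $G^\vee$ gives the sequence required in Lemma~\ref{embed}.
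\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
(1) If $X$ has projective dimension $n<\infty$, then $\Ext^n_H(X,Q)\ne0$ for some free module $Q$, possibly of infinite rank. Since $H$ is noetherian, Theorem~\ref{thmA} gives $\injdim Q\le d$.

(2) This follows from \eqref{ss} and Theorem~\ref{thmA}.

(3) By \cite[Theorem 0.2]{BZ}, a noetherian AS Gorenstein Hopf algebra with bijective antipode has a rigid dualizing complex of this form. Apply Theorem~\ref{thmB}.
\end{proof}

\section{Further questions}\label{s9}

Finite GK dimension guarantees regular growth only on selected ranges of scales, whereas Section~\ref{s7} needs it at all large scales. A positive answer to the first question would settle (Q2) in finite GK dimension. For group algebras it follows from Gromov's theorem \cite{Gr} and the growth formula for nilpotent groups.

\begin{question}
Does every noetherian Hopf algebra of finite GK dimension have doubling growth?
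\end{question}

Our estimates concern the trivial module, and do not address the Auslander condition.

\begin{question}
Are the Hopf algebras in Theorem~\ref{thmB} Auslander Gorenstein?
\end{question}

Finally, the dimension counts above use that tensor products are taken over $\kk$. The setting of \cite{RWZ} would require versions over a separable base.

\begin{question}
Does Theorem~\ref{thmA} hold for noetherian weak Hopf algebras?
\end{question}

\end{document}
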